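\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\CC{{\mathbb C}}
\def\DD{{\mathbb D}}
\def\cA{{\mathcal A}}
\def\cO{{\mathcal O}}
\def\ord{\operatorname{ord}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Differential equations imply modular equations]{Differential equations imply modular equations for $q$-series with integer coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f(q)$ be a power series with integer coefficients that defines a function of Nevanlinna order zero in the unit disc; polynomial growth of the coefficients is enough. Suppose that $f$ satisfies an algebraic differential equation, of any order and any form. We prove that $f$ then satisfies modular equations of every level: for each root of unity $\zeta$, the series $f(\zeta q)$ is algebraic over the field generated by $f$ and its derivatives. No transformation law is assumed. The proof compares the complex rotation $q\mapsto\zeta q$ with its $p$-adic expansion in powers of $\zeta-1$. As applications, an Euler product $\prod(1-q^n)^{c(n)}$ with periodic exponents satisfies an algebraic differential equation if and only if $c$ is even, and the generating function of the partitions into parts from an infinite thin set avoiding infinitely many primes satisfies none.
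\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Write $e(x)=e^{2\pi ix}$, $q=e(\tau)$ with $\Im\tau>0$, and $\Theta=q\,d/dq$. The product $(q;q)_\infty=\prod_{n\ge1}(1-q^n)$, the theta constants and the Eisenstein series are power series with integer coefficients, and they satisfy functional equations of three kinds. The first is the modular relation, which compares the values at $\tau$ and at $-1/\tau$. The second is an algebraic differential equation, such as Jacobi's equation for $\theta$ or Ramanujan's system for $E_2$, $E_4$, $E_6$; see \cite{Ma}. The third kind consists of the modular equations. For example, for each $N\ge1$ the modular polynomial of level $N^2$ gives
\begin{equation}\label{equation:j}
\Phi_{N^2}\bigl(j(\tau),j(\tau+1/N)\bigr)=0 .
\end{equation}
Classically, the last two kinds are consequences of the first.

In \cite{Z1}, Zhang determined what is left of the modular relation for the general product $(x;q)_\infty=\prod_{n\ge0}(1-xq^n)$. The relation persists up to a factor made of a dilogarithm, a Gamma function and the Borel sum of a divergent series. The divergent part disappears for $\eta$ and $\theta$, and in \cite{Z2} he showed that only four such products behave like theta functions at the roots of unity. These papers propose to explain the special identities of $q$-series by the functional equations that the series satisfy. It is then natural to ask whether the three kinds of equations can be separated from each other.

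We show that the second kind forces the third. {\it If a power series $f$ with integer coefficients of polynomial growth satisfies any algebraic differential equation, then for every root of unity $\zeta$ the series $f(\zeta q)$ is algebraic over $\QQ(f,\Theta f,\Theta^2f,\dots)$.} Thus $f$ satisfies an analogue of \eqref{equation:j} for every $N$, although no group is given and nothing is assumed about the equation. Theorem \ref{theorem:main} is the precise statement; its growth condition also admits $1/(q;q)_\infty$ and $1/j$.

\subsection{Earlier work on integral series and differential equations}

By the P\'olya--Carlson theorem \cite{Ca}, an integral series converging in the unit disc is rational or has the unit circle as natural boundary. This settles the case of linear equations with polynomial coefficients. Modular forms show that nonlinear equations are different. The general constraints known for their solutions concern denominators and $p$-adic growth \cite{SS}, or gaps \cite{LR}. Stronger conclusions have been reached when a second functional equation is given, as for Mahler functions \cite{ADH}. The algebraization theorems of Andr\'e \cite{An}, Bost and Charles \cite{BC}, and Calegari, Dimitrov and Tang \cite{CDT} start from an analytic continuation beyond the critical radius. In \cite{CDT} it is supplied by a subgroup of finite index of $SL_2(\ZZ)$. We know of no earlier result that derives modular equations from an arbitrary differential equation.

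Our proof borrows three ideas. That a twist of a $q$-expansion is a $p$-adic limit of polynomials in $\Theta$ is familiar from the theory of $p$-adic modular forms of Serre and Katz \cite{Se,Ka}. Auxiliary series with integer coefficients, estimated close to the unit circle, are used in \cite{BDGP,Ne,Ph}. Our zero estimate is a quantitative form of the argument behind van der Hoeven's zero test \cite{vdH}; see also \cite{CFH}. The point added here is that the differential equation leaves very few residue classes modulo a high power of $\zeta-1$. The resulting divisibility exceeds the loss incurred near the unit circle.

\subsection{Plan of the paper}

Section \ref{section:main} states the main theorem and draws its general consequences: for dissections in \S\ref{subsec:variant}, for growth exponents in \S\ref{subsec:growth}, and for series without zeros in \S\ref{subsec:units}. Section \ref{section:products} applies them to Euler products, to Jackson's Gamma function and to partitions. The proof of the main theorem occupies Section \ref{section:proof}, which is independent of these applications.

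\subsection{Differential equations and Hecke correspondences}

The series $f(\zeta q)$ all solve the same autonomous equation as $f$. By our theorem, this equation has infinitely many solutions that are algebraic over the differential field of one of them. For the equation of $j$, this is the property with which Freitag and Scanlon \cite{FS} produced the first geometrically trivial strongly minimal equation that is not $\omega$-categorical. For Fuchsian uniformizers it characterizes the arithmetic groups \cite{CFN}. Theorem \ref{theorem:main} says that one nonconstant integral solution of moderate growth is enough to produce such correspondences, in any order.

It is tempting to expect that every series covered by the theorem is algebraic over $\CC(q,E_2,E_4,E_6)$. We do not prove this classification, nor do we obtain in general an equation relating $f(q^N)$ to $f(q)$.

\section{Modular equations for differentially algebraic series}\label{section:main}

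A series $f\in\CC[[q]]$ is {\it differentially algebraic} if the field
$$
\CC\langle f\rangle=\CC(f,\Theta f,\Theta^2f,\dots)
$$
has finite transcendence degree $d$ over $\CC$. Since $\Theta q=q$, this is the same as saying that $f$ satisfies a nontrivial polynomial equation in $q,f,f',f'',\dots$. We call $d$ the {\it differential order} of $f$. The series $f,\Theta f,\dots,\Theta^{d-1}f$ then form a transcendence basis of $\CC\langle f\rangle$.

\subsection{Series of order zero}\label{subsec:nevanlinna}

For $g$ meromorphic in the unit disc $\DD$, let $m(r,g)$ be the mean of $\log^+|g|$ on $|q|=r$, and let $T(r,g)$ be the Nevanlinna characteristic. The two agree when $g$ is holomorphic. We say that $g$ has {\it order zero} if $T(r,g)=O\bigl((1-r)^{-\epsilon}\bigr)$ as $r\to1$, for every $\epsilon>0$. We use the following standard facts \cite{Ts,He}.

If a polynomial $P$ has degree at most $w$ in each variable, and the absolute values of its coefficients have sum at most $B$, where $B\ge1$, then
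\begin{equation}\label{equation:N1}
T\bigl(r,P(g_1,\dots,g_m)\bigr)\le\log B+w\sum_iT(r,g_i).
\end{equation}
If $g=aq^n+\cdots$ with $a\ne0$ and $n\ge0$, Jensen's formula gives
\begin{equation}\label{equation:N2}
\log|a|\le T(r,g)+n\log(1/r),\qquad T(r,1/g)=T(r,g)+O(1).
\end{equation}
If $g\not\equiv0$ has order zero, the lemma on the logarithmic derivative gives, for each $j\ge1$,
\begin{equation}\label{equation:N3}
m\bigl(r,g^{(j)}/g\bigr)=O\Bigl(\log\frac1{1-r}\Bigr).
\end{equation}
In particular $\Theta g$ has order zero too.

Let $\cA$ be the set of series $f$ with coefficients in the ring of integers $\cO_F$ of some number field $F\subset\CC$ such that, for every embedding $\sigma:F\to\CC$, the series $\sigma f$ is the Taylor series of a meromorphic function of order zero in $\DD$. The set $\cA$ contains every series in $\ZZ[[q]]$ with polynomially bounded coefficients. It also contains all Euler products with periodic integer exponents; see \S\ref{subsec:periodic}.

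\subsection{Statement of the main result}

\begin{theorem}\label{theorem:main}
Let $f\in\cA$ be differentially algebraic, of differential order $d$. Then, for every root of unity $\zeta$, the series $f(\zeta q)$ is algebraic over the field $\QQ(f,\Theta f,\dots,\Theta^{d-1}f)$.
\end{theorem}

The proof is given in Section \ref{section:proof}. Neither the arithmetic nor the analytic hypothesis can simply be dropped. The function $e^q$ is bounded in $\DD$, and $e^{iq}$ is transcendental over $\CC(q,e^q)$. The series $f=\sum\binom{2n}n^2q^n$ has integer coefficients and satisfies a linear equation, but $f(-q)$ is transcendental over $\CC\langle f\rangle$: it has a logarithmic singularity at $q=-1/16$, where $f$ is regular.

\subsection{A variant for dissections}\label{subsec:variant}

The {\it dissections} of $f=\sum a_nq^n$ are the series $\sum_{n\equiv a\,(N)}a_nq^n$. Those of modulus $N$ span the same vector space as the $f(\zeta q)$ with $\zeta^N=1$. So the theorem may be restated as follows.

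\begin{theorem}\label{theorem:mainbis}
Let $f$ and $d$ be as in Theorem \ref{theorem:main}. The field generated over $\CC$ by all dissections of $f$, of all moduli, and by all their images under powers of $\Theta$, has transcendence degree $d$. In particular, any $d+1$ dissections, and any $d+1$ series $f(\zeta q)$, are algebraically dependent.
\end{theorem}

\begin{proof}
The algebraic closure of $\CC\langle f\rangle$ in $\CC((q))$ is stable under $\Theta$ and contains every $f(\zeta q)$.
\end{proof}

\subsection{Growth exponents at the roots of unity}\label{subsec:growth}

\begin{lemma}\label{lemma:dominant}
Let $h_1,\dots,h_m$ be meromorphic in $\DD$, let $q_k\in\DD$ and let $\phi_k\to+\infty$. Suppose that $\phi_k^{-1}\log|h_i(q_k)|$ tends to a finite limit $\rho_i$ for each $i$. If the $\rho_i$ are linearly independent over $\QQ$, then the $h_i$ are algebraically independent over $\CC$.
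\end{lemma}

\begin{proof}
The numbers $\sum\alpha_i\rho_i$ attached to distinct monomials $\prod h_i^{\alpha_i}$ are distinct. Hence in a nonzero polynomial one term dominates the others along $(q_k)$.
\end{proof}

With Theorem \ref{theorem:mainbis}, this gives a test that involves only leading asymptotics.

\begin{corollary}
Let $f$ and $d$ be as in Theorem \ref{theorem:main}, and let $q_k$, $\phi_k$ be as above. As $\zeta$ runs over the roots of unity, those limits $\lim_k\phi_k^{-1}\log|f(\zeta q_k)|$ that exist and are finite span a $\QQ$-vector space of dimension at most $d$.
\end{corollary}

\subsection{Series without zeros}\label{subsec:units}

\begin{theorem}\label{theorem:units}
Let $u\in\cA$ be differentially algebraic, of differential order $d$, with no zero and no pole in $\DD$. If $\zeta$ is a root of unity of prime order $p>d+1$, then
\begin{equation}\label{equation:units}
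\int_0^{2\pi}\Bigl|\log\Bigl|\frac{u(\zeta re^{i\theta})}{u(re^{i\theta})}\Bigr|\Bigr|\,d\theta=O\Bigl(\log\frac1{1-r}\Bigr)\qquad(r\to1).
\end{equation}
\end{theorem}

\begin{proof}
Put $u_j=u(\zeta^jq)$. Let $\mathcal S$ be the set of $(m_0,\dots,m_{p-1})\in\QQ^p$ for which the mean of $\bigl|\sum m_j\log|u_j|\bigr|$ on $|q|=r$ is $O(\log\frac1{1-r})$. It is a subspace stable under the cyclic shift.

By Theorem \ref{theorem:mainbis}, some distinct monomials in $u_0,\dots,u_d$ are linearly dependent. We follow Borel's classical argument. Choose a minimal dependent family and divide the relation by one of its terms. We get
$$
V_1+\dots+V_s=1,\qquad s\ge1,
$$
where the $V_i$ are linearly independent, and each is a nonzero constant times a Laurent monomial in $u_0,\dots,u_d$ with nonzero exponent vector. Differentiation gives $\sum_iV_i\cdot(V_i^{(j)}/V_i)=0$ for $1\le j<s$. The determinant of these $s$ linear equations in the $V_i$ is their Wronskian divided by $V_1\cdots V_s$, so it is not zero. By Cramer's rule, $V_1$ is a quotient of polynomials in the holomorphic functions $V_i^{(j)}/V_i$. From \eqref{equation:N1}--\eqref{equation:N3} it follows that $T(r,V_1)$ and $T(r,1/V_1)$ are $O(\log\frac1{1-r})$.

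Thus $\mathcal S$ contains a nonzero vector with at most $d+1<p$ nonzero coordinates. Under the cyclic shift, $\QQ^p$ is the sum of two non-isomorphic irreducible pieces: the constant vectors and the vectors of sum zero. Our vector is not constant, so $\mathcal S$ contains the second piece. In particular it contains $(-1,1,0,\dots,0)$.
\end{proof}

\section{Euler products, Jackson's Gamma function and partitions}\label{section:products}

\subsection{Products with periodic exponents}\label{subsec:periodic}

\begin{theorem}\label{theorem:periodic}
Let $c:\ZZ\to\ZZ$ be periodic. The product $u=\prod_{n\ge1}(1-q^n)^{c(n)}$ is differentially algebraic if and only if $c(-n)=c(n)$ for all $n$.
\end{theorem}

Let $N$ be a period of $c$. For $x\in\QQ/\ZZ$, put $\hat c(x)=\frac1N\sum_{n\bmod N}c(n)e(nx)$ if $Nx=0$, and $\hat c(x)=0$ otherwise. Expanding the logarithms, we have
\begin{equation}\label{equation:logu}
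\log u=-\sum_{m\ge1}\frac1m\sum_x\hat c(x)\,\frac{e(-x)q^m}{1-e(-x)q^m}\,.
\end{equation}
On $|q|=r$, the modulus of the last fraction has mean $O\bigl(r^m\log\frac e{1-r}\bigr)$. Hence $T(r,u)=O\bigl(\log^2\frac e{1-r}\bigr)$, and $u\in\cA$. Define
$$
V(x)=\sum_{m\ge1}\frac{\hat c(mx)}{m^2}\,.
$$
The next lemma isolates the dilogarithmic term of the formula in \cite{Z1}. We need it at every root of unity and in a tangential region, so we give a direct proof.

\begin{lemma}\label{lemma:cusp}
Fix $x_0\in\QQ/\ZZ$. For $t=y+i\theta$ tending to $0$ with $y>0$,
$$
\log u\bigl(e(x_0)e^{-t}\bigr)=-\frac{V(x_0)}t+O\Bigl(\log\frac1{|t|}+\frac{|t|}y\Bigr).
$$
\end{lemma}

\begin{proof}
The fraction in \eqref{equation:logu} equals $\omega/(e^{mt}-\omega)$, where $\omega=e(mx_0-x)$ lies in a fixed finite set. Choose $\delta>0$ small. For $m|t|\le\delta$, the fraction is $1/(mt)+O(1)$ if $\omega=1$, and $O(1)$ otherwise. These $m$ contribute $-V(x_0)/t+O(\log\frac1{|t|})$. For $m|t|>\delta$, its modulus is at most $1/(my)$, and these $m$ contribute $O(|t|/y)$.
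\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:periodic}]
If $c$ is even, $u$ is a product of integer powers of factors $(q^M;q^M)_\infty$ and $(q^a;q^N)_\infty(q^{N-a};q^N)_\infty$. By the triple product formula, some power of $u$ is then a meromorphic modular form times a power of $q$. So $u$ is differentially algebraic \cite{Ma}.

Conversely, let $u$ have differential order $d$. Choose a prime $p>d+1$ with $p\equiv1\pmod N$, and put $\zeta=e(1/p)$ and $W(x)=V(x+1/p)-V(x)$. Consider the arc $q=e(x_0)e^{-y-i\theta}$, $|\theta|\le y^{2/3}$. The error in Lemma \ref{lemma:cusp} has integral $o(1)$ over this arc as $y\to0$, and
$$
\Re\frac{W(x_0)}t=\frac{y\,\Re W(x_0)+\theta\,\Im W(x_0)}{y^2+\theta^2}\,.
$$
So the arc contributes at least $\frac23|\Im W(x_0)|\log\frac1y-O(1)$ to the integral \eqref{equation:units} with $r=e^{-y}$. Finitely many such arcs are disjoint when $y$ is small. Theorem \ref{theorem:units} therefore implies
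\begin{equation}\label{equation:sumW}
\sum_{x_0\in\QQ/\ZZ}|\Im W(x_0)|<\infty .
\end{equation}

Fix an integer $h_0$. For each prime $\ell\nmid Np$, there are $\ell-1$ points $x_0=h/(N\ell)$ of $\QQ/\ZZ$ with $h\equiv h_0\pmod N$ and $\ell\nmid h$. Different primes give different points. For such a point, $\hat c(mx_0)$ vanishes unless $\ell\mid m$, and $\hat c(m(x_0+1/p))$ vanishes unless $p\ell\mid m$. As $p\equiv1\pmod N$, we obtain
$$
W(x_0)=(p^{-2}-1)\,\ell^{-2}\,V(h_0/N).
$$
The series $\sum_\ell(\ell-1)/\ell^2$ diverges, so \eqref{equation:sumW} forces $V(h_0/N)$ to be real, for every $h_0$. By M\"obius inversion, $\hat c(x)=\sum_m\mu(m)m^{-2}V(mx)$ is real as well. Since $c$ is real, this means that $c$ is even.
\end{proof}

\subsection{Jackson's Gamma function}

Recall that $\Gamma_q(s)=(1-q)^{1-s}(q;q)_\infty/(q^s;q)_\infty$.

\begin{corollary}
Let $s$ be a positive rational number. The function $q\mapsto\Gamma_q(s)$ on $(0,1)$ satisfies an algebraic differential equation if and only if $2s\in\ZZ$.
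\end{corollary}

\begin{proof}
Write $s=a/N$ and replace $q$ by $q^N$. The question reduces to the same one for $(q^a;q^N)_\infty$. Up to a rational factor, this is the product whose exponent $c$ is the indicator function of $a\bmod N$, and $c$ is even exactly when $N\mid2a$.
\end{proof}

\subsection{Partitions into parts from a thin set}

For a set $A$ of positive integers, let $A(x)$ be the number of its elements not exceeding $x$. We call $A$ {\it thin} if $A(x)=O(x^\epsilon)$ for every $\epsilon>0$.

\begin{theorem}\label{theorem:thin}
Let $A$ be an infinite thin set. Suppose that there are infinitely many primes each of which divides only finitely many elements of $A$. Then the generating function $\prod_{a\in A}(1-q^a)^{-1}$ of the partitions into parts from $A$ satisfies no algebraic differential equation.
\end{theorem}

The theorem applies to every infinite set of integers composed of finitely many primes, for instance to any infinite subset of $\{2^i3^j\}$, and to every infinite thin set of pairwise coprime integers. For the set of all powers of one integer, the product is a Mahler function and the result is known \cite{ADH}. Here no functional equation and no regularity of $A$ is required.

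\begin{proof}
Put $u=\prod_{a\in A}(1-q^a)$. On $|q|=r$ we have $\log|u|\le\sum_{a\in A}r^a$, so $u\in\cA$. Suppose that $u$ is differentially algebraic. For a prime $p$ as in the statement,
$$
\prod_{\zeta^p=1}u(\zeta q)=u(q^p)\prod_{a\in A,\ p\mid a}\frac{(1-q^a)^p}{1-q^{pa}}\,,
$$
and the last product is finite. By Theorem \ref{theorem:main}, all the series $v_p=u(q^p)/u(q)$ are algebraic over the field generated by $q$ and $\CC\langle u\rangle$, which has finite transcendence degree. We show that they are nevertheless algebraically independent.

For $0<\epsilon\le1$, let $X=X_\epsilon$ be a point where $A(x)x^{-\epsilon}$ attains its maximum on $[1,\infty)$, and put $Y=X/\epsilon$. For each fixed $x\ge1$ we have $A(X)\ge A(x)x^{-\epsilon}$, so $A(X)\to\infty$ as $\epsilon\to0$. Moreover, for every $\lambda>0$,
$$
\frac{A(\lambda Y)}{A(X)}\le(\lambda/\epsilon)^\epsilon\le2\max(1,\lambda),
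$$
and the left side is at least $1$ when $\lambda\ge\epsilon$. It therefore tends to $1$ for each $\lambda$.

The function $\psi(\lambda)=\log(1+e^{-\lambda}+\dots+e^{-(p-1)\lambda})$ decreases from $\log p$ to $0$, and its derivative decays exponentially. We have
$$
\log v_p(e^{-1/Y})=\sum_{a\in A}\psi(a/Y)=\int_0^\infty A(\lambda Y)\,\bigl(-\psi'(\lambda)\bigr)\,d\lambda .
$$
By dominated convergence, $A(X)^{-1}\log v_p(e^{-1/Y})\to\log p$. The numbers $\log p$ are linearly independent over $\QQ$, and Lemma \ref{lemma:dominant} gives the contradiction.
\end{proof}

\section{Proof of Theorem \ref{theorem:main}}\label{section:proof}

Throughout this section, $f\in\cA$ has coefficients in $\cO_F$ and differential order $d$, and $f_j=\Theta^jf$. We may assume $d\ge1$, since otherwise $f$ is constant. A linear relation over $\CC$ between series with coefficients in $F$ is a system of linear equations over $F$. Hence algebraic dependence of such series over $\CC$, over $F$ and over $\QQ$ are equivalent.

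We need a bound for the number of independent differential polynomials in $f$ (\S\ref{subsec:dimension}) and a bound for orders of vanishing (\S\ref{subsec:zero}). The first yields an auxiliary series divisible by a high power of $\zeta-1$ (\S\ref{subsec:auxiliary}). The second shows that such a series must be zero (\S\ref{subsec:end}).

\subsection{A preparatory count}\label{subsec:dimension}

Give the monomial $f_{j_1}\cdots f_{j_s}$ the weight $\sum(j_i+1)$, and let $E_m$ be the $F$-vector space spanned by the monomials of weight at most $m$. Then $E_mE_{m'}\subset E_{m+m'}$ and $\Theta E_m\subset E_{m+1}$.

\begin{lemma}\label{lemma:dimension}
We have $\dim_FE_m=O(m^d)$.
\end{lemma}

\begin{proof}
Let $Q\in F[Y_0,\dots,Y_d]$ be irreducible with $Q(f_0,\dots,f_d)=0$. The series $S=(\partial Q/\partial Y_d)(f_0,\dots,f_d)$ is not zero. Differentiating the equation shows that the algebra $B=F[f_0,\dots,f_d,1/S]$ is stable under $\Theta$. Let $B_m$ be the span of the products of at most $m$ of these $d+2$ generators. There is an integer $c\ge1$ with $\Theta B_m\subset B_{m+c}$ for all $m$. Hence $f_j\in B_{1+cj}$ and $E_m\subset B_{cm}$. Since $B$ has Krull dimension $d$, we have $\dim B_m=O(m^d)$.
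\end{proof}

\subsection{A zero estimate}\label{subsec:zero}

Let $\ord$ denote the order of vanishing at $q=0$. This point may be a singular point of the differential equation. Nesterenko's estimate \cite{Ne} is sharper than the following one, but it requires a hypothesis on invariant subvarieties that we do not have.

\begin{lemma}\label{lemma:zero}
Let $g_1,\dots,g_m\in\CC[[q]]$ be differentially algebraic. There is a constant $C$ such that, for every $w\ge2$ and every polynomial $P$ of degree at most $w$, either $P(g_1,\dots,g_m)=0$ or $\ord P(g_1,\dots,g_m)\le w^C$.
\end{lemma}

\begin{proof}
{\it Reduction to one series.} We use Kolchin's primitive element theorem \cite{Ko}. It states that if an ordinary differential field of characteristic zero contains a nonconstant, then any extension generated by finitely many differentially algebraic elements is generated by one element. So the differential field $K$ generated over $\CC(q)$ by the $g_i$ is generated by one series $y$. After multiplication by a power of $q$, we may take $y\in\CC[[q]]$.

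Extend $\Theta$ to $\CC[q,Y_0,Y_1,\dots]$ by $\Theta Y_i=Y_{i+1}$; it does not raise the total degree. Put $\mathcal R_s=\CC[q,Y_0,\dots,Y_s]$ and $\mathcal R_{-1}=\CC[q]$. Write $P[y]$ for $P(q,y,\Theta y,\dots)$. Let $h$ be the transcendence degree of $K$ over $\CC(q)$. Then $P[y]\ne0$ for every nonzero $P\in\mathcal R_{h-1}$, and there is an irreducible $Q\in\mathcal R_h$ with $Q[y]=0$ and $(\partial Q/\partial Y_h)[y]\ne0$. The $g_i$ are quotients of elements of $\mathcal R_h$ evaluated at $y$, with a common denominator. It is therefore enough to prove, for $-1\le s\le h$:
\begin{quote}
$(\mathrm Z_s)$\ If $P\in\mathcal R_s$ has total degree at most $w$ and $P[y]\ne0$, then $\ord P[y]\le w^{O(1)}$.
\end{quote}
Here and below, the implied constants depend only on $y$.

{\it The induction.} The statement $(\mathrm Z_{-1})$ is clear. Assume $(\mathrm Z_{s-1})$, with $0\le s\le h$. Since $P$ has at most $w$ irreducible factors, we may suppose that $P$ is irreducible and involves $Y_s$. Put $n=\ord P[y]$. If $R\in\mathcal R_s$ has degree $w^{O(1)}$ and is not divisible by $P$, then
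\begin{equation}\label{equation:resultant}
\min\bigl(n,\ord R[y]\bigr)\le w^{O(1)}.
\end{equation}
Indeed, the ideal $(P,R)$ contains a nonzero element of $\mathcal R_{s-1}$ of degree $w^{O(1)}$, namely the resultant in $Y_s$, or $R$ itself if $R$ is free of $Y_s$. This element does not vanish at $y$, and $(\mathrm Z_{s-1})$ applies to it.

If $s=h$, we take $R=Q$. It is not divisible by $P$, because $Q$ is irreducible and $P[y]\ne0$. So \eqref{equation:resultant} bounds $n$.

Now let $s<h$, and put $S=\partial P/\partial Y_s$ and $b=\ord S[y]$. By \eqref{equation:resultant} with $R=S$, we may assume that $b\le w^{O(1)}$ and $n>2b$. For $j\ge1$ we have $\Theta^jP=SY_{s+j}+T_j$, where $T_j\in\mathcal R_{s+j-1}$ has degree at most $w$. Using these relations to eliminate $Y_h,\dots,Y_{s+1}$ in turn from $Q$, we find $\nu\ge0$ and $R\in\mathcal R_s$ with
\begin{equation}\label{equation:Ritt}
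S^\nu Q\equiv R\pmod{\Theta P,\dots,\Theta^{h-s}P},\qquad\deg R\le(w+1)^h\deg Q .
\end{equation}
Since $\Theta$ does not lower the order, $\ord R[y]\ge n$. If $P$ does not divide $R$, then \eqref{equation:resultant} bounds $n$. It remains to treat the case where $P$ divides $R$.

{\it A nearby solution.} We work in the integral domain $\CC[\ell][[q]]$, with $\Theta\ell=1$. For a nonzero polynomial $\lambda$, the operator $\lambda(\Theta)$ acts on $q^k\CC[\ell]$ as $\lambda(k+d/d\ell)$. This action is surjective, and it is injective when $\lambda(k)\ne0$. Expand
$$
P[y+\varepsilon]=P[y]+L\varepsilon+M(\varepsilon),\qquad L=\sum_{i\le s}\frac{\partial P}{\partial Y_i}[y]\,\Theta^i=\sum_{i\ge\mu}q^i\lambda_i(\Theta),
$$
where $\lambda_\mu\ne0$, $\mu\le b$, and $M$ collects the terms of degree at least two in $\varepsilon,\dots,\Theta^s\varepsilon$.

Suppose that $\ord\varepsilon\ge n-\mu$ and $\ord P[y+\varepsilon]\ge k$, where $k\ge n$. This holds for $\varepsilon=0$ and $k=n$. By surjectivity, there is $\delta\in q^{k-\mu}\CC[\ell]$ such that $L\delta$ cancels the term in $q^k$ of $P[y+\varepsilon]$. The difference $M(\varepsilon+\delta)-M(\varepsilon)$ has order at least $(n-\mu)+(k-\mu)>k$. Hence $\ord P[y+\varepsilon+\delta]\ge k+1$. Passing to the limit, we obtain $\varepsilon$ with
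$$
P[y+\varepsilon]=0,\qquad\ord\varepsilon\ge n-b>b .
$$
We have $\varepsilon\ne0$ because $P[y]\ne0$, and $S[y+\varepsilon]\ne0$ because $\ord\varepsilon>b$. Since $P$ divides $R$, relation \eqref{equation:Ritt} gives $Q[y+\varepsilon]=0$.

Finally, expand $Q[y+\varepsilon]$ in the same way. Its linear part is not zero; let $q^{\mu'}\lambda'(\Theta)$ be its lowest term. Choose an integer $k_0$ greater than $\mu'$ and than every integer root of $\lambda'$. This integer depends only on $y$. If $k=\ord\varepsilon$ were at least $k_0$, the linear part would have order exactly $\mu'+k$, while the other terms would have order at least $2k>\mu'+k$. This contradicts $Q[y+\varepsilon]=0$. Hence $n<b+k_0$, which proves $(\mathrm Z_s)$.
\end{proof}

\subsection{The auxiliary series}\label{subsec:auxiliary}

Let $\zeta\ne1$ be a root of unity of prime power order. Enlarge $F$ so that $\zeta\in F$, and put
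$$
\varpi=\zeta-1,\qquad\kappa=|N_{F/\QQ}(\varpi)|,\qquad g=f(\zeta q).
$$
As $\varpi$ is neither zero nor a unit, $\kappa\ge2$. The operator $\binom\Theta j$ multiplies $q^n$ by the integer $\binom nj$. So it preserves $\cO_F[[q]]$, and the binomial formula for $\zeta^n=(1+\varpi)^n$ gives
\begin{equation}\label{equation:binomial}
\varphi(\zeta q)\equiv\sum_{j<k}\varpi^j\binom\Theta j\varphi\pmod{\varpi^k\cO_F[[q]]}
\end{equation}
for every $\varphi\in\cO_F[[q]]$ and every $k\ge1$.

\begin{lemma}\label{lemma:auxiliary}
There is a constant $C_1$ with the following property. Let $w\ge2$ be an integer and let $k=\lfloor w^{1+1/(d+1)}\rfloor$. Then there is a nonzero $P\in\ZZ[X_0,\dots,X_d]$, of degree less than $w$ in each variable and with coefficients at most $e^{C_1w}$ in absolute value, such that
$$
P(f_0,\dots,f_{d-1},g)\in\varpi^k\cO_F[[q]].
$$
\end{lemma}

\begin{proof}
For $\alpha\in\{0,\dots,w-1\}^{d+1}$, put
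$$
G_\alpha=f_0^{\alpha_0}\cdots f_{d-1}^{\alpha_{d-1}}\sum_{j<k}\varpi^j\binom\Theta j\bigl(f^{\alpha_d}\bigr).
$$
This series lies in $\cO_F[[q]]$. By \eqref{equation:binomial} with $\varphi=f^{\alpha_d}$, it is congruent to $f_0^{\alpha_0}\cdots f_{d-1}^{\alpha_{d-1}}g^{\alpha_d}$ modulo $\varpi^k$. It also lies in $E_m$ for $m=(d^2+1)w+k\le(d^2+2)k$.

Let $\Lambda\subset\cO_F[[q]]$ be the $\cO_F$-module generated by the $G_\alpha$. It is finitely generated and torsion-free, and its rank $\rho$ is $O(k^d)$ by Lemma \ref{lemma:dimension}. Since $k^{d+1}\le w^{d+2}$, there is a constant $C_1>0$ independent of $w$ such that
$$
\#(\Lambda/\varpi^k\Lambda)=\kappa^{k\rho}\le\exp(C_1w^{d+2}).
$$
There are $w^{d+1}$ indices $\alpha$. So the number of families of integers $(x_\alpha)$ with $0\le x_\alpha\le e^{C_1w}$ exceeds $\exp(C_1w^{d+2})$. Two of them give the same class of $\sum x_\alpha G_\alpha$ modulo $\varpi^k\Lambda$. Their difference provides the coefficients of $P$.
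\end{proof}

\subsection{End of the proof of Theorem \ref{theorem:main}}\label{subsec:end}

\begin{proof}
First let $\zeta$ be as in \S\ref{subsec:auxiliary}, and suppose that $f_0,\dots,f_{d-1},g$ are algebraically independent. For $P$ as in Lemma \ref{lemma:auxiliary}, the series $G=P(f_0,\dots,f_{d-1},g)$ is then not zero. Write $G=aq^n+\cdots$ with $a\ne0$. The series $g$ is differentially algebraic, so Lemma \ref{lemma:zero} gives $n\le w^{C_2}$, with $C_2\ge1$ independent of $w$.

Since $\varpi^k$ divides $a$, we have $|N_{F/\QQ}(a)|\ge2^k$. Hence some embedding $\sigma$ of $F$ satisfies
\begin{equation}\label{equation:lower}
\log|\sigma a|\ge\frac{k\log2}{[F:\QQ]}\,.
\end{equation}
The functions $\sigma f_j=\Theta^j(\sigma f)$ have order zero by \S\ref{subsec:nevanlinna}. So does $\sigma g$, which is obtained from $\sigma f$ by a rotation. Take $r=1-w^{-C_2}$, so that $n\log(1/r)\le2$. By \eqref{equation:N2} and \eqref{equation:N1}, for every $\epsilon>0$,
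\begin{align*}
\log|\sigma a|&\le2+\log\bigl(w^{d+1}e^{C_1w}\bigr)+w\Bigl(T(r,\sigma g)+\sum_{j<d}T(r,\sigma f_j)\Bigr)\\
&=O\bigl(w^{1+\epsilon C_2}\bigr).
\end{align*}
Choose $\epsilon$ with $\epsilon C_2<1/(d+1)$. For large $w$, this contradicts \eqref{equation:lower}, since $k=\lfloor w^{1+1/(d+1)}\rfloor$. Therefore $f(\zeta q)$ is algebraic over $\CC\langle f\rangle$ whenever $\zeta$ has prime power order.

Now let $\Omega$ be the algebraic closure of $\CC\langle f\rangle$ in $\CC((q))$; it is stable under $\Theta$. The substitution $q\mapsto\zeta q$ is an automorphism of $\CC((q))$ commuting with $\Theta$. If it sends $f$ into $\Omega$, it sends $\CC\langle f\rangle$, and hence $\Omega$, into $\Omega$. So the set of $\zeta$ with $f(\zeta q)\in\Omega$ is closed under multiplication. Every root of unity is a product of roots of unity of prime power order, and thus belongs to this set.

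Consequently $f_0,\dots,f_{d-1},f(\zeta q)$ are algebraically dependent over $\CC$, and hence over $\QQ$. The first $d$ of these series are algebraically independent, and the theorem follows.
\end{proof}

\end{document}
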